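\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newcommand\cA{{\mathcal A}}
\newcommand\cF{{\mathcal F}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\dd{{\mathrm d}}
\newcommand\db{{\bar\partial}}
\newcommand\ddb{{\sqrt{-1}\,\partial\bar\partial}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\title{Regular foliations on manifolds of Fano type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
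We show that every regular foliation on a complex projective manifold of Fano type is the relative tangent bundle of a smooth morphism with rationally connected fibers. This proves Touzet's conjecture for these manifolds, in every dimension and every rank.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A complex projective manifold of dimension at least two carries many holomorphic foliations, but almost all of them have singular points. Regular foliations are expected to be especially rare when the manifold contains many rational curves. For example, by Brunella's classification \cite{Bru97}, the only regular foliations by curves on rational surfaces are the rulings of Hirzebruch surfaces. Touzet conjectured that this pattern persists in all dimensions: a regular foliation on a rationally connected projective manifold should be induced by a smooth morphism with rationally connected fibers (see \cite{Dru17} and \cite{Fig22}).

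The conjecture holds for rational homogeneous manifolds \cite{LBP16}, for foliations whose anticanonical class is nef \cite{CH19}, and for codimension one foliations on threefolds $X$ with $-K_X$ nef \cite{Fig22}. The result closest to ours is due to Druel \cite{Dru17}, who proved the conjecture for weak Fano manifolds, that is, when $-K_X$ is nef and big. In codimension one, Druel, Pereira, Pym and Touzet recently obtained a version for foliations on weak Fano manifolds with small singular locus \cite{DPPT26}. In the weak Fano case the determinant of the normal bundle of the foliation is nef, and one can exploit Bott's vanishing theorem for its powers.

In birational geometry, weak Fano manifolds belong to the larger class of varieties of Fano type. These are the normal projective varieties $X$ carrying an effective $\Q$-divisor $B$ such that $(X,B)$ is klt and $-(K_X+B)$ is ample. They are rationally connected \cite{Zha06}. They include all projective toric varieties and, more generally, all Mori dream spaces with log terminal Cox ring \cite{GOST15}. On such a manifold $K_X$ may be positive on some curves, and the nefness of the normal determinant is no longer available. Our main result is Touzet's conjecture for this whole class.

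\begin{thm}\label{thm:main}
Let $X$ be a projective manifold of Fano type and let $\cF\subseteq T_X$ be a regular foliation. Then there is a smooth morphism $f\colon X\to Y$ onto a projective manifold, with rationally connected fibers, such that $\cF=T_{X/Y}$.
\end{thm}

We do not settle the conjecture for arbitrary rationally connected manifolds, see Remark \ref{rem:limit}. The theorem has the following finiteness consequence.

\begin{cor}\label{cor:finite}
A projective manifold of Fano type carries only finitely many regular foliations. For each of them, the space of leaves and the general leaf are of Fano type.
\end{cor}

The difficulty in Theorem \ref{thm:main} is to show that the leaves are algebraic. We say that a line bundle is \emph{flat along} a regular foliation $\cF$ if it can be defined by transition functions which are locally constant on the leaves. The determinant of the normal bundle is an example. The next theorem produces rational first integrals from such line bundles, with no nefness assumption.

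\begin{thm}\label{thm:first-integral}
Let $\cF$ be a regular foliation on a projective manifold $X$ of Fano type, and let $\cL$ be a line bundle which is flat along $\cF$. Then for any $s_0,s_1\in H^0(X,\cL)$ with $s_0\neq 0$, the rational function $s_1/s_0$ is constant along the leaves of $\cF$.
\end{thm}

The minimal model program then shows that we obtain enough first integrals in this way. This step does not require regularity.

\begin{prop}\label{prop:mmp}
Let $\cF$ be a foliation on a projective manifold $X$ of Fano type, and let $N$ be a divisor with $\cO_X(N)\cong\det(T_X/\cF)$. Assume that, for every integer $m>0$, the quotient of any two nonzero sections of $\cO_X(mN)$ is constant along the leaves of $\cF$. Then the general leaf of $\cF$ is algebraic, and its closure is rationally connected.
\end{prop}

Let us describe the proof of Theorem \ref{thm:first-integral}. We work on the manifold $W\subseteq X\times X$ of pairs of nearby points on the same leaf. The vanishing of $H^i(X,\cO_X)$ for $i>0$ implies that the diagonal defines a Dolbeault class on $W$ which cannot be approximated by exact forms. Since $\cL$ is flat along $\cF$, its two pullbacks to $W$ are isomorphic. We use this to move a small amount of curvature from the first factor of $X\times X$ to the second. If $s_1/s_0$ varied along the leaves, we would gain one positive direction, which is just what the $L^2$ method needs to approximate the diagonal class by exact forms. The manifold $W$ need not have any convexity, so we apply the $L^2$ method on the envelope of holomorphy of a dense open subset of $W$.

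The germ of $W$ along the diagonal is the graph used in the algebraicity criteria of Bogomolov--McQuillan \cite{BM16} and Bost \cite{Bos01}. Envelopes of holomorphy and related convexity arguments appear in the work of Ilyashenko \cite{Ily98} and Brunella \cite{Bru10} on foliations by curves. The $L^2$ estimate with an error term is Demailly's (see \cite{Dem} and \cite{Dem16}). The plan of recovering the fibration from the normal determinant follows \cite{Dru17}.

All varieties are defined over $\C$. Section \ref{sec:prelim} fixes the terminology and states the results that we quote. Section \ref{sec:graph} constructs $W$ and the diagonal class, and Section \ref{sec:L2} contains the $L^2$ estimate. We prove Proposition \ref{prop:mmp} in Section \ref{sec:mmp}, and the two theorems and the corollary in Section \ref{sec:proof}.

\section{Foliations and varieties of Fano type}\label{sec:prelim}

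By a foliation on a normal variety $X$ of dimension $n$, we mean a saturated subsheaf $\cF\subseteq T_X$ with $[\cF,\cF]\subseteq\cF$. We always write $r$ for its rank and $q=n-r$ for its codimension. A rational function $z$ is constant along the leaves if $\dd z$ vanishes on $\cF$. A leaf is algebraic if its Zariski closure has dimension $r$.

The foliation is regular if $X$ is smooth and the normal sheaf $\cN=T_X/\cF$ is locally free. In this case $X$ is covered by Euclidean open subsets $V_i$ with submersions $\tau_i\colon V_i\to\C^q$ such that $\cF|_{V_i}=\ker\dd\tau_i$. Locally on $V_i\cap V_j$, we have $\tau_j=h_{ij}\circ\tau_i$ for a biholomorphism $h_{ij}$ between open subsets of $\C^q$. The functions $\det(\dd h_{ij})\circ\tau_i$ are transition functions for $\det\cN$. Hence $\det\cN$ and all its powers are flat along $\cF$.

We will use the following form of Reeb stability.

\begin{thm}[{\cite[Corollary 2.11]{Hoe07}}]\label{thm:reeb}
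Let $\cF$ be a regular foliation on a projective manifold $X$. If $\cF$ has a compact rationally connected leaf, then there is a smooth morphism $f\colon X\to Y$ with connected fibers onto a projective manifold such that $\cF=T_{X/Y}$.
\end{thm}

All fibers of $f$ are then rationally connected, by the deformation invariance of this property \cite{KMM92}.

Let $X$ be of Fano type. The Kawamata--Viehweg vanishing theorem gives $H^i(X,\cO_X)=0$ for $i>0$. By restricting or pulling back the boundary, we see that the general fiber of a fibration on $X$ is of Fano type, and so is any normal finite cover of $X$ which is \'etale in codimension one. The image of $X$ under a fibration onto a normal projective variety is of Fano type as well \cite[Lemma 2.8]{PS09}. The minimal model program on $X$ takes the following form, see \cite[Corollary 1.3.2]{BCHM10} and \cite[Section 2]{PS09}.

\begin{thm}\label{thm:mds}
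Let $X$ be a $\Q$-factorial variety of Fano type and $N$ a divisor on $X$. There are a birational map $\varphi\colon X\dashrightarrow X'$ to a $\Q$-factorial variety of Fano type, whose inverse contracts no divisor, and a morphism with connected fibers $g\colon X'\to Y'$ onto a normal projective variety, such that one of the following holds for $N'=\varphi_*N$.
\begin{enumerate}
\item $\dim Y'<\dim X'$ and $-N'$ is $g$-ample.
\item $N'\sim_\Q g^*H$ for an ample $\Q$-divisor $H$, and $g\circ\varphi$ is the map defined by $|mN|$ for all sufficiently divisible $m>0$.
\end{enumerate}
\end{thm}

Finally, we need two vanishing theorems for the sheaves of reflexive forms $\Omega_Z^{[j]}=(\Omega_Z^j)^{**}$. The second one also uses the rational connectedness of varieties of Fano type.

\begin{thm}[{\cite[Theorems 7.2 and 5.1]{GKKP11}}]\label{thm:gkkp}
Let $Z$ be a normal projective variety.
\begin{enumerate}
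\item If $Z$ is klt, and if $D$ is a $\Q$-Cartier Weil divisor with an injection $\cO_Z(D)\to\Omega_Z^{[j]}$, then $\kappa(Z,D)\leqslant j$.
\item If $Z$ is of Fano type, then $H^0(Z,\Omega_Z^{[j]})=0$ for all $j>0$.
\end{enumerate}
\end{thm}

\section{The graph of a regular foliation}\label{sec:graph}

In this section $\cF$ is a regular foliation of rank $r$ on a projective manifold $X$ of dimension $n$, and $\cL$ is a line bundle which is flat along $\cF$. We denote by $\Delta\subseteq X\times X$ the diagonal, and by $p_1,p_2$ the two projections as well as their restrictions to submanifolds.

\begin{lemma}\label{lem:graph}
There are a Euclidean open neighborhood $U$ of $\Delta$ and a connected closed complex submanifold $W\subseteq U$ of dimension $n+r$, containing $\Delta$, with the following properties.
\begin{enumerate}
\item The maps $p_1,p_2\colon W\to X$ are submersions.
\item The differential $\dd p_2$ maps $\ker\dd p_1\subseteq T_W$ isomorphically onto $p_2^*\cF$.
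\item There is an isomorphism $p_2^*\cL\cong p_1^*\cL$ on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose finitely many submersions $\tau_i\colon V_i\to\C^q$ defining $\cF$, and frames $e_i$ of $\cL|_{V_i}$ whose transition functions $g_{ij}$ are locally constant on the leaves. We may assume that there are open subsets $V_i'\Subset V_i$ which cover $X$. Every point of $V_i\cap V_j$ has a neighborhood on which $\tau_i$ and $\tau_j$ have the same fibers, and on which $g_{ij}$ is constant on these fibers.

Fix a Riemannian distance on $X$. By compactness, there is a number $\rho>0$ with the following two properties. If $x\in V_i'$ and $\operatorname{dist}(x,y)<\rho$, then $y\in V_i$. If in addition $x\in V_j'$, then
\begin{equation}\label{eq:gluing}
\tau_i(x)=\tau_i(y)\ \Longleftrightarrow\ \tau_j(x)=\tau_j(y)\ \Longrightarrow\ g_{ij}(x)=g_{ij}(y).
\end{equation}
Put $U=\{(x,y)\mid\operatorname{dist}(x,y)<\rho\}$. On $U\cap p_1^{-1}(V_i')$, the equation $\tau_i(x)=\tau_i(y)$ defines a closed submanifold of codimension $q$. By \eqref{eq:gluing}, these submanifolds glue to a closed submanifold of $U$. Let $W$ be its connected component containing $\Delta$.

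The tangent space of $W$ at $(x,y)$ consists of the pairs $(\xi,\eta)$ such that $\dd\tau_i(\xi)=\dd\tau_i(\eta)$. This gives (1) and (2). By \eqref{eq:gluing} again, the local isomorphisms $p_2^*e_i\mapsto p_1^*e_i$ glue on $W$, which gives (3).
\end{proof}

Write $\omega_X=\Omega_X^n$ and set
\[
\cM=p_1^*\omega_X^{-1}.
\]
The wedge product of an $\cM$-valued $(n+r,r)$-form and an $\cM^{-1}$-valued $(0,n)$-form on $W$ is a scalar form of top degree.

\begin{lemma}\label{lem:pairing}
Assume that $H^i(X,\cO_X)=0$ for all $i>0$. Then there are an $\cM$-valued $(n+r,r)$-form $v$ and an $\cM^{-1}$-valued $(0,n)$-form $\beta$ on $W$, both smooth, $\db$-closed and compactly supported, such that
\[
\int_W v\wedge\beta\neq 0.
\]
\end{lemma}

\begin{proof}
Dolbeault cohomology with compact supports can be computed either with smooth forms or with currents. Thus every compactly supported $\db$-closed current, with values in a holomorphic line bundle on a complex manifold, is the sum of a smooth compactly supported $\db$-closed form and the $\db$ of a compactly supported current. We will use this twice.

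For $k=1,2$, a $p_k^*\omega_X$-valued $(0,n)$-form restricts to an $(n,n)$-form on $\Delta\cong X$, so it can be integrated over $\Delta$. The integral vanishes on $\db$-exact forms by Stokes' theorem. Fix a smooth $(n,n)$-form $\theta$ on $X$ with integral one. We view it as an $\omega_X$-valued $(0,n)$-form, and denote by $\theta_k$ its pullback by $p_k$. Then $\theta_k$ is a $\db$-closed $p_k^*\omega_X$-valued form with $\int_\Delta\theta_k=1$.

Since $\omega_{X\times X}\otimes\cM=p_2^*\omega_X$, integration over $\Delta$ is a functional on $\cM$-valued $(2n,n)$-forms. In other words, it is a $\db$-closed $\cM^{-1}$-valued current of bidegree $(0,n)$, with compact support in $U$. Let $\widetilde\beta$ be a smooth $\db$-closed representative with compact support in $U$, extended by zero to $X\times X$. Its pairing with $\theta_2$ is one, so its class in $H^n(X\times X,p_1^*\omega_X)$ is not zero. By the K\"unneth formula and our assumption,
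\[
H^n(X\times X,p_1^*\omega_X)=\bigoplus_i H^{n-i}(X,\omega_X)\otimes H^i(X,\cO_X)=\C\cdot[\theta_1].
\]
Hence $[\widetilde\beta]=c\,[\theta_1]$ with $c\neq0$, and therefore $\int_\Delta\widetilde\beta=c$. Put $\beta=\widetilde\beta|_W$. It has compact support because $W$ is closed in $U$.

Next we view integration over $\Delta$ as a functional on $\cM^{-1}$-valued $(0,n)$-forms on $W$. This is a compactly supported $\db$-closed $\cM$-valued current of bidegree $(n+r,r)$ on $W$. If $v$ is a smooth compactly supported $\db$-closed representative, then
\[
\int_W v\wedge\beta=\int_\Delta\beta=c\neq0.\qedhere
\]
\end{proof}

\section{An \texorpdfstring{$L^2$}{L2} estimate with an error term}\label{sec:L2}

The curvature that we will produce is only semipositive, and it degenerates too fast to solve the $\db$-equation exactly. Approximate solutions will suffice. The next lemma is a variant of Demailly's estimates, and we include its proof for completeness.

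\begin{lemma}\label{lem:L2}
Let $S$ be a Stein manifold of dimension $d$ with a K\"ahler form $\alpha$, which need not be complete, and let $1\leqslant r\leqslant d$. Let $\Phi$ be a smooth plurisubharmonic function on $S$ such that $\ddb\Phi$ has rank at least $d-r+1$ at every point. Write
\[
\|u\|^2=\int_S|u|_\alpha^2\,e^{-\Phi}\,\dd V_\alpha.
\]
Let $v$ be a $\db$-closed $(d,r)$-form with $\|v\|<\infty$. Then there are sequences of $(d,r-1)$-forms $u_k$ and of $(d,r)$-forms $w_k$, all of finite norm, such that
\[
v=\db u_k+w_k\quad\text{and}\quad\|w_k\|\to0.
\]
\end{lemma}

\begin{proof}
Choose a complete K\"ahler form $\alpha'$ on $S$, and set $\alpha_\delta=\alpha+\delta\alpha'$ for $\delta\geqslant0$. A subscript $\delta$ on a norm or an inner product refers to $\alpha_\delta$ and the weight $e^{-\Phi}$. For $\epsilon\geqslant0$, consider the operator
\[
A_{\epsilon,\delta}=[\ddb\Phi+\epsilon\alpha,\Lambda_{\alpha_\delta}]
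\]
on $(d,r)$-forms. Its eigenvalues are the sums of $r$ of the $d$ eigenvalues of $\ddb\Phi+\epsilon\alpha$ with respect to $\alpha_\delta$. By the rank assumption, the smallest eigenvalue $\lambda$ of $A_{0,0}$ is positive at every point. For $\epsilon>0$, put
\[
C(\epsilon)=\int_S\frac{|v|_\alpha^2}{\lambda+r\epsilon}\,e^{-\Phi}\,\dd V_\alpha.
\]
This is finite, and $\epsilon\,C(\epsilon)\to0$ as $\epsilon\to0$ by dominated convergence.

Fix $\epsilon,\delta>0$. By the monotonicity lemma for forms of top holomorphic degree \cite[Lemma VIII.6.3]{Dem}, we have $\|v\|_\delta\leqslant\|v\|$ and
\[
\langle A_{\epsilon,\delta}^{-1}v,v\rangle_\delta\leqslant\langle A_{\epsilon,0}^{-1}v,v\rangle_0\leqslant C(\epsilon).
\]
Let $\gamma$ be a $(d,r)$-form in the domain of the Hilbert adjoint $\db^*$, and let $\gamma'$ be its orthogonal projection to $\ker\db$. Then $\db^*\gamma'=\db^*\gamma$ and $\langle v,\gamma'\rangle_\delta=\langle v,\gamma\rangle_\delta$. Since $\alpha_\delta$ is complete and $\alpha\leqslant\alpha_\delta$, the Bochner--Kodaira--Nakano inequality gives
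\[
\langle A_{\epsilon,\delta}\gamma',\gamma'\rangle_\delta\leqslant\|\db^*\gamma'\|_\delta^2+r\epsilon\|\gamma'\|_\delta^2.
\]
Hence, by the Cauchy--Schwarz inequality,
\[
|\langle v,\gamma\rangle_\delta|^2\leqslant C(\epsilon)\left(\|\db^*\gamma\|_\delta^2+r\epsilon\|\gamma\|_\delta^2\right).
\]
The Hahn--Banach theorem now provides forms $u$ and $w$ with
\[
v=\db u+w\quad\text{and}\quad\|u\|_\delta^2+\frac1{r\epsilon}\|w\|_\delta^2\leqslant C(\epsilon).
\]
As $\delta\to0$, the metrics $\alpha_\delta$ converge to $\alpha$ uniformly on compact subsets. Passing to weak limits in $L^2_{\mathrm{loc}}$, we obtain a solution which satisfies the same bound with $\delta=0$. For this solution $\|w\|^2\leqslant r\epsilon\,C(\epsilon)$. We conclude by taking $\epsilon=1/k$.
\end{proof}

\section{The minimal model program for the normal determinant}\label{sec:mmp}

\begin{proof}[Proof of Proposition \ref{prop:mmp}]
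Apply Theorem \ref{thm:mds} to $N$, and let $\cF'$ be the foliation induced by $\cF$ on $X'$. Since $\varphi^{-1}$ contracts no divisor, $N'$ represents the determinant of the normal sheaf of $\cF'$.

Let $X^\circ\subseteq X'$ be the open subset where $X'$ is smooth and $\cF'$ is regular. Its complement has codimension at least two. Let $Z$ be a general fiber of $g$, let $k=\dim Z$, and put $Z^\circ=Z\cap X^\circ$. Then $Z$ is klt and of Fano type, the complement of $Z^\circ$ in $Z$ has codimension at least two, and $g$ is smooth along $Z^\circ$. In particular, the normal bundle of $Z^\circ$ in $X^\circ$ is trivial. The restriction $D=-N'|_Z$ is a well-defined $\Q$-Cartier Weil divisor class on $Z$.

Suppose first that we are in case (1) of Theorem \ref{thm:mds}, so that $k\geqslant1$ and $D$ is ample. The determinant of the conormal bundle of $\cF'$ is a line subbundle
\[
\cO_{Z^\circ}(D)\subseteq\Omega^q_{X^\circ}|_{Z^\circ}.
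\]
The bundle on the right has a filtration whose graded pieces are direct sums of copies of the bundles $\Omega^j_{Z^\circ}$. Hence there is an injection $\cO_Z(D)\to\Omega_Z^{[j]}$ for some $0\leqslant j\leqslant k$. Theorem \ref{thm:gkkp}(1) gives $j=k$. Then $K_Z-D$ is linearly equivalent to an effective divisor, so $K_Z$ is big. This is impossible, as $-K_Z$ is big and $k\geqslant 1$.

We are therefore in case (2), and $D\sim_\Q0$. The function field of $Y'$ is generated by quotients of sections of $\cO_X(mN)$. By assumption, it follows that $\cF'$ is tangent to the general fibers of $g$. Thus $\cF'|_{Z^\circ}$ is a subbundle of $T_{Z^\circ}$ of corank $k-r$. As $Z^\circ$ has trivial normal bundle, the determinant of $T_{Z^\circ}/\cF'|_{Z^\circ}$ is $\cO_{Z^\circ}(-D)$. We obtain an injection
\[
\cO_Z(D)\to\Omega_Z^{[k-r]}.
\]
Let $\widetilde Z\to Z$ be the cyclic cover defined by the torsion class $D$. It is \'etale in codimension one, so $\widetilde Z$ is of Fano type. The pullback of $D$ is linearly trivial, so $\widetilde Z$ carries a nonzero reflexive form of degree $k-r$. By Theorem \ref{thm:gkkp}(2), we have $k=r$.

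Consequently, $\cF$ is the foliation by the fibers of $g\circ\varphi$. The closure of its general leaf is birational to $Z$, and hence is rationally connected.
\end{proof}

\section{Proofs of the theorems}\label{sec:proof}

We begin with Theorem \ref{thm:first-integral}, whose proof takes up the first three subsections. We argue by contradiction, and assume that the differential of
\[
z_1=s_1/s_0
\]
does not vanish identically on $\cF$. In particular $r\geqslant1$. Let $W$ be the manifold of Lemma \ref{lem:graph}. Since $X$ is of Fano type, Lemma \ref{lem:pairing} applies, and we fix forms $v$ and $\beta$ as in that lemma.

\subsection{A singular metric on the graph}\label{sub:metric}

Choose an effective $\Q$-divisor $B=\sum b_jB_j$ such that $(X,B)$ is klt and $-(K_X+B)$ is ample. Then $\omega_X^{-1}$ has a singular Hermitian metric $h$ which is smooth outside the support of $B$, and whose curvature there is the restriction of a K\"ahler form $\alpha_X$ on $X$. In a local frame, $h$ is a smooth positive multiple of $\prod|g_j|^{-2b_j}$, where $g_j$ is a local equation of $B_j$.

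Choose also a smooth Hermitian metric $h_\cL$ on $\cL$, with curvature form $\vartheta$. By Lemma \ref{lem:graph}(3), we may regard $p_2^*s_0$ and $p_2^*s_1$ as sections of $p_1^*\cL$ on $W$. We measure them with the metric coming from the \emph{first} factor, and set
\[
\psi=\log\left(|p_2^*s_0|^2_{p_1^*h_\cL}+|p_2^*s_1|^2_{p_1^*h_\cL}\right).
\]
For a real number $t>0$, we define a singular metric on $\cM|_W$ by
\[
h_W=(p_1^*h)\,e^{-t\psi}.
\]

\begin{lemma}\label{lem:metric}
If $t>0$ is small enough, then $\alpha_X-t\vartheta$ is a K\"ahler form on $X$, and $h_W$ is locally integrable and locally bounded below by a smooth metric.
\end{lemma}

\begin{proof}
The first assertion follows from the compactness of $X$. Locally on $W$, the metric $h_W$ is a smooth positive multiple of $(G_1\circ p_1)(G_2\circ p_2)^t$, where
\[
G_1=\prod|g_j|^{-2b_j},\qquad G_2=\left(|s_0|_{h_\cL}^2+|s_1|_{h_\cL}^2\right)^{-1}.
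\]
Both functions are locally bounded below by positive constants. This gives the lower bound.

There is a number $a>1$ such that $(X,aB)$ is klt, which means that $G_1^a$ is locally integrable. Let $a'$ be the conjugate exponent. Since $s_0\neq0$ and $X$ is compact, $G_2^{ta'}$ is integrable for small $t$. Local integrability is preserved under pullback by the submersions $p_1$ and $p_2$. H\"older's inequality then shows that $h_W$ is locally integrable.
\end{proof}

From now on we fix such a number $t$.

\subsection{Passing to an envelope of holomorphy}\label{sub:envelope}

Choose rational functions $z_2,\dots,z_n$ on $X$ such that, at the generic point, $\dd z_1,\dots,\dd z_r$ restrict to a basis of $\cF^*$, and $\dd z_1,\dots,\dd z_n$ form a basis of $\Omega_X^1$. Let $X_0\subseteq X$ be a nonempty affine open subset on which the $z_i$ are regular and on which both conditions hold at every point. We also require that $X_0$ meets neither the support of $B$ nor the zero locus of $s_0$.

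Set $W_0=W\cap(X_0\times X_0)$. It is the complement of a proper analytic subset of $W$, and so it is connected. By Lemma \ref{lem:graph}(2), the map
\begin{equation}\label{eq:zeta}
\zeta=(z_1\circ p_1,\dots,z_n\circ p_1,\ z_1\circ p_2,\dots,z_r\circ p_2)\colon W_0\to\C^{n+r}
\end{equation}
is a local biholomorphism. Holomorphic functions separate the points of $W_0$, because $X_0\times X_0$ is affine. Thus $W_0$ is a Riemann domain over $\C^{n+r}$.

Let $S$ be its envelope of holomorphy. By the theorems of Cartan--Thullen and Oka \cite[Section 5.4]{Hor90}, $S$ is a connected Stein manifold containing $W_0$ as an open subset, every holomorphic function on $W_0$ extends uniquely to $S$, and the extension of $\zeta$ is a local biholomorphism.

We trivialize $\cM|_{W_0}$ by $p_1^*e$, where $e$ is the frame of $\omega_X^{-1}|_{X_0}$ dual to $\dd z_1\wedge\dots\wedge\dd z_n$. In this way, $\cM$-valued forms on $W_0$ become scalar forms. The next lemma transports all our data to $S$.

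\begin{lemma}\label{lem:envelope}
The following properties hold.
\begin{enumerate}
\item The projections extend to holomorphic maps $p_1,p_2\colon S\to X_0$, and $\alpha=p_1^*\alpha_X+p_2^*\alpha_X$ is a K\"ahler form on $S$.
\item The function $\Phi=-\log|p_1^*e|^2_{h_W}$ on $W_0$ extends to a smooth plurisubharmonic function on $S$, and $\ddb\Phi$ has rank $n+1$ everywhere.
\item The extension by zero of $v|_{W_0}$ is a smooth $\db$-closed form on $S$, which is square integrable with respect to $\alpha$ and $e^{-\Phi}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Embed $X_0$ as a closed subvariety of an affine space. The coordinates of $p_1$ and $p_2$ extend to $S$, and by the identity theorem the extensions satisfy the equations of $X_0$. For the same reason, formula \eqref{eq:zeta} holds on $S$. As $\zeta$ is a local biholomorphism, the map $(p_1,p_2)\colon S\to X_0\times X_0$ is an immersion. Hence $\alpha$ is K\"ahler.

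(2) On $W_0$, both $p_2^*s_0$ and $p_1^*s_0$ are frames of $p_1^*\cL$. So $p_2^*s_0=J\cdot p_1^*s_0$ for a nowhere vanishing holomorphic function $J$. Both $J$ and $1/J$ extend to $S$, and therefore the extension of $J$ has no zeros. The function
\[
\phi=-\log|e|_h^2+t\log|s_0|^2_{h_\cL}
\]
is smooth on $X_0$, and $\ddb\phi=\alpha_X-t\vartheta>0$. By the definition of $h_W$, we have
\[
\Phi=\phi\circ p_1+t\log\left(1+|z_1\circ p_2|^2\right)+t\log|J|^2
\]
on $W_0$. The right-hand side is a smooth function on $S$. In the local coordinates $\zeta$, its first term is a strictly plurisubharmonic function of $\zeta_1,\dots,\zeta_n$, its second term is a strictly subharmonic function of $\zeta_{n+1}$, and its third term is pluriharmonic. This proves (2).

(3) Let $K\subseteq W$ be the support of $v$, which is compact. We claim that $K\cap W_0$ is closed in $S$. Let $(x_j)$ be a sequence in $K\cap W_0$ converging to $x\in S$. After passing to a subsequence, it also converges in $W$ to a point $x'\in K$. By continuity, $p_k(x')=p_k(x)$ for $k=1,2$, and these points belong to $X_0$ by (1). Thus $x'\in W_0$. Since $S$ is Hausdorff, $x=x'$, which proves the claim.

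It follows that the extension by zero is smooth and $\db$-closed. The formula defining $\alpha$ also gives a K\"ahler form on $W$, and the two forms agree on $W_0$. The squared norm of the extension is therefore $\int_W|v|^2_{\alpha,h_W}\,\dd V_\alpha$. It is finite by Lemma \ref{lem:metric}.
\end{proof}

\subsection{First integrals}\label{sub:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:first-integral}]
We keep the notation and the assumption above. The dimension of $S$ is $d=n+r$, so that $d-r+1=n+1$. By Lemma \ref{lem:envelope}, we can apply Lemma \ref{lem:L2} to the extension by zero of $v|_{W_0}$. We restrict the resulting forms to $W_0$, and view them again as $\cM$-valued forms. This gives
\begin{equation}\label{eq:approx}
v=\db u_k+w_k\quad\text{on }W_0,
\end{equation}
where $u_k$ and $w_k$ are square integrable with respect to $\alpha$ and $h_W$, and the norm of $w_k$ tends to zero.

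Locally on $W$, the metric $h_W$ is bounded below by a smooth metric. Hence $u_k$ and $w_k$ have $L^2_{\mathrm{loc}}$ coefficients on the whole of $W$, and $w_k\to0$ in $L^2_{\mathrm{loc}}(W)$. A $\db$-equation between forms with $L^2_{\mathrm{loc}}$ coefficients extends across proper analytic subsets \cite[Lemma VIII.7.3]{Dem}. So \eqref{eq:approx} holds on $W$ in the sense of currents.

Since $\beta$ is smooth, $\db$-closed and compactly supported in $W$, we deduce that
\[
\int_W v\wedge\beta=\int_W w_k\wedge\beta\longrightarrow0\quad\text{as }k\to\infty.
\]
This contradicts Lemma \ref{lem:pairing}. Hence $s_1/s_0$ is constant along the leaves of $\cF$.
\end{proof}

\subsection{The fibration}

\begin{proof}[Proof of Theorem \ref{thm:main}]
All powers of $\det(T_X/\cF)$ are flat along $\cF$. By Theorem \ref{thm:first-integral}, the assumption of Proposition \ref{prop:mmp} is satisfied. Thus the Zariski closure $Z$ of a general leaf is a rationally connected variety of dimension $r$.

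The local vector fields in $\cF$ are tangent to $Z$ at its general points, so their flows preserve $Z$. In a foliated chart $\mathbb D^r\times\mathbb D^q$, the subvariety $Z$ is therefore of the form $\mathbb D^r\times A$ for an analytic subset $A\subseteq\mathbb D^q$. Since $\dim Z=r$, the set $A$ is discrete. Hence $Z$ is smooth, and it is a compact leaf. The result now follows from Theorem \ref{thm:reeb}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
By Theorem \ref{thm:main}, a regular foliation is the relative tangent bundle of a fibration $f\colon X\to Y$ onto a projective manifold. Up to an isomorphism of the base, $f$ is determined by the face of $\overline{NE}(X)$ that it contracts. The cone theorem shows that $\overline{NE}(X)$ is polyhedral, so it has finitely many faces. As recalled in Section \ref{sec:prelim}, both $Y$ and the general fiber of $f$ are of Fano type.
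\end{proof}

\begin{example}\label{ex:elliptic}
In Theorem \ref{thm:first-integral}, the Fano type assumption cannot be replaced by the semiampleness of $-K_X$. Let $E$ be an elliptic curve with a nonzero vector field $\partial_z$, and let $w$ be an affine coordinate on $\mathbb P^1$. The vector field $\partial_z+w\partial_w$ defines a regular foliation on $X=E\times\mathbb P^1$. Its normal bundle is the pullback of $\cO_{\mathbb P^1}(2)$. The function $w$ is a quotient of two sections of this bundle, and it is not constant along the leaves.
\end{example}

\begin{remark}\label{rem:limit}
Lemma \ref{lem:pairing} holds on every rationally connected manifold. However, the construction in Subsection \ref{sub:metric} needs a locally integrable metric on $\omega_X^{-1}$ with strictly positive curvature, in order to absorb the term $t\vartheta$. The Fano type assumption is used again in Section \ref{sec:mmp}. For these reasons, our argument does not cover rationally connected manifolds which are not of Fano type.
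\end{remark}

\end{document}
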